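\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\sl The critical decay of full-dimensional Diophantine tori in nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical decay rate in Bourgain's theorem on full-dimensional invariant tori for the equation
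\[
iu_t-u_{xx}+T_vu+|u|^4u=0,\quad x\in\T:=\R/(2\pi\Z),
\]
where $T_v$ is a Fourier multiplier. For the Fourier amplitudes
\[
a_j=\eps\exp\bigl(-c\log^\sigma\la j\bigr),\quad \la j:=\max\{1,|j|\},
\]
the threshold is $\sigma=2$. If $\sigma=2$, $c$ is large and $\eps$ is small, every frequency vector satisfying Bourgain's Diophantine condition is carried by an analytic torus for a suitable multiplier. This was known for $\sigma>2$. If $1<\sigma<2$, or if $\sigma=2$ and $c$ is small, we construct a Diophantine frequency vector for which, along a sequence $\eps\to0$, no multiplier yields even a continuous torus of bounded distortion. The same failure occurs, with a single frequency vector, for all sufficiently large polynomial decay exponents. Hence Bourgain's theorem does not extend to the polynomial scale proposed by Kuksin. The obstruction is a binary tree of nested small divisors, which amplifies six-wave interactions until a resonant angle behaves like a tilted pendulum.

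\medskip\noindent
{\bf Keywords:} Full-dimensional invariant tori, critical action decay, converse KAM theory, small divisors, nonlinear Schr\"odinger equations

\smallskip\noindent
{\bf 2020 Mathematics Subject Classification:} 37K55, 35Q55, 35B15
\end{abstract}

\section{Introduction}

\textit{How slowly may the actions of a full-dimensional torus decay, if the torus is to persist for every Diophantine frequency?} Kuksin \cite[Problem~7.1]{Kuk04} and Bourgain \cite{Bou04} asked whether such tori of Hamiltonian PDEs survive when the actions decay like a power. For the quintic nonlinear Schr\"odinger equation (NLS), Bourgain \cite{Bou05} then realized Diophantine frequencies on tori with actions $e^{-c\sqrt{|j|}}$, by adjusting a Fourier multiplier. Later work approached the power scale by weakening the decay in this theorem. Cong \cite{Con24} reached $\exp(-c\log^\sigma|j|)$ with $\sigma>2$ and suggested that this might be optimal.

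We prove that the exponent $2$ is the threshold. The theorem holds at this exponent when $c$ is large. It fails when $c$ is small, and it fails below this exponent.

\subsection{Main results}

For a real sequence $v=(v_j)_{j\in\Z}$, consider
\begin{equation}\label{eq:nls}
iu_t-u_{xx}+T_vu+|u|^4u=0,\quad x\in\T,\quad T_ve^{ijx}=v_je^{ijx}.
\end{equation}
With $u=\sum_jq_je^{ijx}$ and $I_j=|q_j|^2$, this is the system $\dot q_j=i\partial_{\bar q_j}H$, where
\[
H=\sum_{j\in\Z}(j^2+v_j)I_j+H_6,\quad H_6=\frac13\int_\T|u|^6\frac{dx}{2\pi}.
\]
Let $\Z_*^\Z$ be the set of finitely supported integer sequences. For $\kappa\ge1$ and $\gamma>0$, Bourgain's Diophantine class $\mathcal D_{\kappa,\gamma}$ consists of the vectors $\omega$ with $\omega_j-j^2\in[0,1]$ and
\begin{equation}\label{eq:DC}
\dist(\omega\cdot\ell,\Z)\ge\frac\gamma{D_\kappa(\ell)},\quad
D_\kappa(\ell):=\prod_{j\in\Z}\bigl(1+\ell_j^2\la j^{2\kappa}\bigr),\quad 0\ne\ell\in\Z_*^\Z.
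\end{equation}
These classes increase with $\kappa$, and \cite{Con24} uses $\kappa=2$. Given $\sigma\ge1$ and $c,\eps>0$, put
\begin{equation}\label{eq:a}
a_j=\eps e^{-\varphi(j)},\quad \varphi(x)=c\log^\sigma\la x.
\end{equation}
The case $\sigma=1$ is polynomial decay. By scaling, $\eps^4$ plays the role of a coupling constant.

A \textit{torus with frequency $\omega$, amplitudes $a$ and distortion at most $\Gamma$} is a map
\begin{equation}\label{eq:torus}
U_j(\theta)=a_je^{i\theta_j+f_j(\theta)},\quad\theta\in\T^\Z,\quad\sup_{j,\theta}|f_j(\theta)|\le\Gamma,
\end{equation}
such that $t\mapsto U(\theta+\omega t)$ solves \eqref{eq:nls} coordinatewise for every $\theta$. The complex functions $f_j$ are only required to be continuous in the product topology.

\begin{theorem}\label{thm:A}
Let $\kappa\ge1$ and $\gamma>0$. Suppose that $\sigma>2$, or that $\sigma=2$ and $c\ge1600\kappa$. There are $\eps_*,C>0$, depending only on $\kappa,\gamma,\sigma,c$, with the following property. For every $0<\eps<\eps_*$ and every $\omega\in\mathcal D_{\kappa,\gamma}$, there is $v$ with $\sup_j|j^2+v_j-\omega_j|\le2\eps^2$ such that \eqref{eq:nls} has an embedded analytic torus with frequency $\omega$, amplitudes \eqref{eq:a} and distortion at most $C\eps$.
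\end{theorem}

\begin{theorem}\label{thm:B}
There is an absolute constant $\gamma_0>0$ such that the following holds. Suppose that
\begin{equation}\label{eq:range}
\sigma=2,\ c\le10^{-21},\qquad\text{or}\qquad 1<\sigma<2,\qquad\text{or}\qquad\sigma=1,\ c\ge10^{11}.
\end{equation}
Then there are $\omega\in\mathcal D_{1,\gamma_0}$ and a sequence $\eps_k\downarrow0$ with this property: for every $\Gamma>0$ and all sufficiently large $k$, there is no real sequence $v$ for which \eqref{eq:nls} has a torus with frequency $\omega$, amplitudes $\eps_ke^{-\varphi(j)}$ and distortion at most $\Gamma$. When $\sigma=1$, one vector $\omega$ serves for all $c\ge10^{11}$.
\end{theorem}

Theorem~\ref{thm:B} concerns the smallest of the Diophantine classes, so the critical exponent is $\sigma=2$ for every $\kappa$. It excludes the tori themselves, with arbitrary comparison constants and without any differentiability assumption.

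\begin{remark}\label{rem:all}
The proof also shows that, given $\Gamma$ and a pair $(\sigma,c)$ in \eqref{eq:range}, every sufficiently small $\eps$ admits some $\omega\in\mathcal D_{1,\gamma_0}$ without such a torus.
\end{remark}

\begin{remark}
The numerical constants are not optimized. We do not locate a critical value of $c$ at $\sigma=2$, and we do not treat polynomial exponents below $10^{11}$. The frequencies we construct are exceptional, and Theorem~\ref{thm:B} makes no assertion about almost every frequency.
\end{remark}

\subsection{Background}

Bourgain's construction \cite{Bou05} treats all Fourier modes at once. It rests on the observation that, in a nearly resonant monomial, the two largest modes are controlled by the others. Cong, Liu, Shi, and Yuan \cite{CLSY18} extended it to every Gevrey decay. Biasco, Massetti, and Procesi \cite{BMP21} recast it as a counterterm theorem in majorant norms. Smoother multipliers and large families of Gevrey tori were obtained in \cite{CGP23,BCGP24}.

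Finite Sobolev regularity was reached in \cite{BMP23}, for tori built on a sparse set of modes. Without external parameters, Bernier, Gr\'ebert, and Robert \cite{BGR24} constructed infinite-dimensional tori, and Bernier and Procesi \cite{BP26} constructed full-dimensional ones whose reference actions decrease superexponentially. For two-sided bounds on every action, the slowest decay in this line of work is that of Cong \cite{Con24}, extended to $x$-dependent nonlinearities by Wu \cite{Wu25}. The restriction $\sigma>2$ already appears in P\"oschel's theorem for lattices with spatial structure \cite{Pos90}. Theorem~\ref{thm:B} shows that for \eqref{eq:nls} the exponent $2$ is imposed by the dynamics.

The closest negative result, and our starting point, is due to Tong and Li \cite{TL26}. They construct a multiplier whose linear frequencies satisfy the inequality \eqref{eq:DC}. For this multiplier and small coupling, no trajectory keeps all its actions within $30\%$ of a profile $A\la j^{-M}$, provided that $3<M<4\kappa+\frac12$. Their obstruction is a single four-mode resonance, so larger exponents require weaker Diophantine conditions, and superpolynomial decay is out of its reach. They also propose the decay $\exp(-c\log^2|j|(\log\log|j|)^{1+\eta})$ as a next target for the existence theory. Theorem~\ref{thm:A} reaches the borderline without the iterated logarithm.

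Neither negative statement contains the other. In \cite{TL26} the multiplier is fixed and the frequency is free. Here the frequency is fixed and the multiplier is free, which is the setting of the existence theorems \cite{Bou05,CLSY18,BMP21,Con24}.

We borrow several tools. The majorant norms are modelled on \cite{BMP21}, and the averaging step is of the type used in Nekhoroshev theory \cite{Pos93}. Prescribing small divisors on blocks while keeping the other directions random, and the use of fractional moments, come from \cite{TL26}; a related frequency construction appears in \cite{YL26}. Resonant dynamics of the quintic equation was studied by Gr\'ebert and Thomann \cite{GT12}. The nested configuration below is the worst case allowed by the counting of small divisors that goes back to Siegel \cite{Sie42}.

\subsection{Proof strategy}

For Theorem~\ref{thm:A}, the $s$th KAM step divides the radius of mode $j$ by $(1+2^{-s/4}|j|)^{C\kappa}$. Mode $j$ is thus affected during $O(\log|j|)$ steps, and the total loss is $\exp(C\kappa\log^2|j|)$. The proof of Theorem~\ref{thm:B} shows that a loss of this order occurs. It has three ingredients.
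\begin{itemize}
\item Near a large mode $n$, we arrange six-wave resonances at the leaves of two binary trees of depth $S$. Siblings of level $s$ have almost opposite divisors of size $\delta_s=\delta^{2^s}$. This is compatible with \eqref{eq:DC} when $\delta\ge1/n$. Averaging one level turns coefficients $c_s$ into $c_{s+1}\approx c_s^2/\delta_s^2$, so that $c_s\approx\delta_s^{-s}$.
\item All other interactions must remain negligible during these $S$ steps. Condition \eqref{eq:DC} is too weak for this. We instead construct subadditive weights on the harmonics, adapted to a random frequency, whose decrease pays for every accidental small divisor.
\item At the two roots, the interactions exceed the squares of their divisors. One resonant angle then moves in a tilted pendulum potential. A continuous torus must pass through a configuration from which this angle runs away, contradicting \eqref{eq:torus}.
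\end{itemize}
The last step takes place when $e^{-6\varphi(n)}\approx\delta^{S+1}$. Since $S$ can be as large as a small multiple of $\log(1/\delta)$, the mechanism works up to $\varphi(n)\approx\log^2n$.

Section~\ref{sec:norms} sets up the averaging step, and Section~\ref{sec:A} proves Theorem~\ref{thm:A}. Section~\ref{sec:freq} describes the frequency vector. Sections~\ref{sec:cascade} and~\ref{sec:pendula} carry out the amplification and derive the contradiction. Section~\ref{sec:completion} completes the proof of Theorem~\ref{thm:B}, apart from the selection of the frequency, which is done in Section~\ref{sec:aux}.

\section{Majorant norms and an averaging step}\label{sec:norms}

\subsection{Frames and norms}

Let $\mathcal L=\{\ell\in\Z_*^\Z:\sum_j\ell_j=\sum_jj\ell_j=0\}$ and $|\ell|=\sum_j|\ell_j|$. Nonzero elements of $\mathcal L$ have $|\ell|\ge4$. The \textit{modes} of $\ell$ are the indices $j$, each repeated $|\ell_j|$ times. For a positive sequence $r$, write
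\[
q^\ell=\prod_jq_j^{\ell_j^+}\bar q_j^{\,\ell_j^-},\quad r^{[\ell]}=\prod_jr_j^{|\ell_j|}.
\]
A sequence $\chi$ is \textit{submultiplicative} if $\chi_{-j}=\chi_j\ge1$ and $\chi_{j+j'}\le\chi_j\chi_{j'}$. Conservation of momentum then gives
\begin{equation}\label{eq:submult}
\chi^{[\ell]}\ge\chi_j^2,\quad\ell\in\mathcal L,\ j\in\supp\ell.
\end{equation}
We shall use an elementary criterion. If $h$ is even and continuous, and $0\le xh'(x)\le h(x)$ for $x\ge x_0$, then
\begin{equation}\label{eq:quasi}
h\ge-C,\quad h(x+y)\le h(x)+h(y)+C.
\end{equation}
Indeed, $h(\max\{|x|,x_0\})$ is nonnegative and subadditive, and it differs from $h$ by a bounded function.

A \textit{frame} is a triple of sequences $(I^*,r,w)$ with $I^*\ge0$, $w>0$, $I^*+w\le r^2$ and $\sum_jr_j^2<\infty$. A \textit{length} is an even subadditive function $\psi:\mathcal L\to[0,\infty)$ with $\psi(0)=0$. Put $J=I-I^*$. We expand Hamiltonians, modulo constants, as $P=\sum_{k,\ell}P_{k\ell}J^kq^\ell$, where $k\ge0$ is finitely supported and the \textit{harmonic} $\ell$ lies in $\mathcal L$. For $1\le g\le3$, set
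\begin{equation}\label{eq:norm}
\|P\|=\sup_j\frac1{w_j}\sum_{k,\ell}(k_j+|\ell_j|)\,|P_{k\ell}|\,w^kr^{[\ell]}e^{\psi(\ell)+g(|k|+|\ell|)}.
\end{equation}
If $r$ is even and $r*r\le br$, then $\|H_6\|\le Cb^4$ in the frame $(0,r,r^2)$ with $\psi=0$. On the complex polydisc $|J|\le ew$, any functions $N(I)$ and $C(I)$ satisfy
\begin{equation}\label{eq:cauchy}
|\partial_{I_j}N|\le\|N\|,\qquad |C(I)|\,r^{[\ell]}\le w_j\|C(I)q^\ell\|\quad(j\in\supp\ell).
\end{equation}

\begin{lemma}\label{lem:frames}
\emph{(a)} If $|I^{**}-I^*|+w'\le w$ and $w'\ge tw$, re-expansion in the frame $(I^{**},r,w')$ multiplies the norm by at most $1/t$.

\emph{(b)} Let $\chi$ be submultiplicative and $\mathcal C\subset\Z$. Replace $r$ by $r/\chi$, and replace $w_j$ by $tw_j$ for $j\in\mathcal C$ and by $tw_j/\chi_j^2$ for $j\notin\mathcal C$. The contribution of $J^kq^\ell$ to \eqref{eq:norm} is multiplied by at most
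\[
t^{|k|-1}\,\frac{\max\bigl(\{1\}\cup\{\chi_j^2:j\in\supp\ell\setminus\mathcal C\}\bigr)}{\chi^{[\ell]}}\le t^{|k|-1}.
\]
\end{lemma}
\begin{proof}
Part (a) follows from the binomial formula, since re-expansion does not increase $k$. In (b), the factor $\chi_j^2$ coming from $1/w_j$ is cancelled by $w^k$ if $k_j\ge1$. Otherwise only $j\in\supp\ell$ contributes. The last inequality is \eqref{eq:submult}.
\end{proof}

We use the bracket $\{P,F\}=i\sum_j(\partial_{q_j}P\,\partial_{\bar q_j}F-\partial_{\bar q_j}P\,\partial_{q_j}F)$. Thus
\begin{equation}\label{eq:monomials}
\{J^kq^\ell,J^{k'}q^{\ell'}\}=iJ^{k+k'}q^\ell q^{\ell'}\sum_j\left(\frac{\ell_jk_j'-k_j\ell_j'}{J_j}+\frac{\ell_j^+\ell_j'^-{}-\ell_j^-\ell_j'^+}{I_j}\right).
\end{equation}

\begin{lemma}\label{lem:bracket}
For a fixed frame and length, $\|\{P,F\}\|_{g-d}\le d^{-1}\|P\|_g\|F\|_g$.
\end{lemma}
\begin{proof}
Put $\nu_j=k_j+|\ell_j|$, and define $\nu'$ likewise. The product $q^\ell q^{\ell'}$ equals $q^{\ell+\ell'}$ times a monomial in $I=I^*+J$, and $I^*+w\le r^2$. Hence the $j$th term of \eqref{eq:monomials} has weighted size at most $\nu_j\nu_j'/w_j$ times the product of the two weights. Its monomials have multiplicities at most $\nu+\nu'$. Consider the part of \eqref{eq:norm} carrying the multiplicity $\nu$. Summing first over the monomials of $F$ and then over $j$ gives the factor $\|F\|_g|\nu|$, and $|\nu|e^{-d|\nu|}\le1/(ed)$. The part carrying $\nu'$ is symmetric.
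\end{proof}

\subsection{The averaging step}

Fix $\omega$ and $\vartheta>0$, and let $\Pi$ project onto the harmonics with $|\omega\cdot\ell|\ge\vartheta$. Starting from $P^0=P$, define $F^\iota=\Pi F^\iota$ and $P^{\iota+1}$ by
\[
\{\omega\cdot I,F^\iota\}=-\Pi P^\iota,\quad
\omega\cdot I+P^{\iota+1}=e^{\{\cdot,F^\iota\}}(\omega\cdot I+P^\iota),\quad0\le\iota<m.
\]
Write $P^+=P^m$. If $P$ has real coefficients, so does $P^+$.

\begin{lemma}\label{lem:average}
Let $\|P\|_g\le E$, $0<d\le1$ and $11mE/(d\vartheta)\le\mu\le1/2$. With parameter $g-d$,
\[
\|P^+\|\le2E,\quad\|\Pi P^+\|\le\mu^mE,\quad\|(1-\Pi)(P^+-P)\|\le2\mu E,\quad\sum_\iota\|F^\iota\|\le\frac{2E}\vartheta\le\mu.
\]
Suppose further that $m\ge2$ and $P=N(I)+W+R$, where $W=\Pi W$, $\|N\|_g,\|W\|_g\le E$ and $\|R\|_g\le\mu^3E$. If $F=\Pi F$ solves $\{\omega\cdot I,F\}=-W$, then
\begin{equation}\label{eq:third}
(1-\Pi)P^+=N+(1-\Pi)\Bigl(\tfrac12\{W,F\}+\bigl\{\{\tfrac12N+\tfrac13W,F\},F\bigr\}\Bigr)+O(\mu^3E).
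\end{equation}
\end{lemma}
\begin{proof}
We have
\[
P^{\iota+1}=(1-\Pi)P^\iota+\sum_{l\ge1}\frac{\{\cdot,F^\iota\}^l}{l!}\Bigl(P^\iota-\frac{\Pi P^\iota}{l+1}\Bigr).
\]
Spend $d/m$ of the parameter $g$ at each step. By Lemma~\ref{lem:bracket}, the $l$th operator has norm at most $(em\|F^\iota\|/d)^l$, and $\|F^\iota\|\le\|\Pi P^\iota\|/\vartheta$. Induction gives $\|P^\iota\|\le2E$ and $\|P^{\iota+1}-(1-\Pi)P^\iota\|\le\mu^{\iota+1}E$. The first assertions follow.

Under the further assumptions, up to $O(\mu^3E)$ we have
\[
P^1=N+\{N+\tfrac12W,F\}+\bigl\{\{\tfrac12N+\tfrac13W,F\},F\bigr\},\quad P^2=(1-\Pi)P^1+\{N,F^1\}.
\]
Bracketing with $N$ preserves harmonics, so $1-\Pi$ annihilates $\{N,F\}$ and $\{N,F^1\}$. The later steps change $(1-\Pi)P^2$ by $O(\mu^3E)$.
\end{proof}

\subsection{Implementation along trajectories}\label{sec:flows}

Fix $a$ and $\Gamma\ge0$, and put $\bar a=e^{\Gamma+2}a$. A frame is \textit{admissible} if $r/\bar a$ is submultiplicative. Its \textit{domain} is the set where $|\log(|q_j|/a_j)|\le\Gamma+1$ and $|J_j|\le w_j$ for all $j$. By \eqref{eq:submult}, $\bar a^{[\ell]}/\bar a_j^2\le r^{[\ell]}/r_j^2$ for $j\in\supp\ell$. On the domain, the vector field of $P$ therefore satisfies
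\begin{equation}\label{eq:field}
|\dot I_j|\le w_j\|P\|,\quad|\dot q_j/q_j|\le C_\Gamma\|P\|.
\end{equation}
Use the variables $\arg q_j$ and $I_j/\min\{w_j,a_j^2\}$ with the supremum metric. Since $g\ge1$, the same computation bounds the vector field by $C_\Gamma\|P\|$ on a complex neighbourhood of fixed width. It is thus Lipschitz, and solutions exist and are unique while they stay in the domain. Adding $\omega\cdot I$ only adds constants to the angular velocities.

Let $\Phi$ be the composition of the time-one maps of the $F^\iota$. Wherever these flows stay in the domain, $\Phi$ sends solutions of $\omega\cdot I+P^+$ to solutions of $\omega\cdot I+P$. For a generating function with finitely many monomials this is the classical change of variables. The general case follows by truncation and dominated convergence in the integrated equations.

Finally, the monomials involving a mode $|j|>n$ have total weighted size at most $\|P\|\sum_{|j|>n}w_j$, and the factor $e^{g(|k|+|\ell|)}$ controls high degrees. All our series therefore converge uniformly on norm-bounded sets. Consequently, \textit{brackets, re-expansions and flows are continuous when coefficients, centres and points carry the product topology.}

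\section{Persistence at the borderline decay}\label{sec:A}

In this section $\psi=0$, $\bar a=e^2a$, and $\eps$ is small. For $s\ge0$, put
\[
\vartheta_s=\eps^{2^s},\quad d_s=(s+2)^{-2},\quad G_s(x)=540\kappa\log\bigl(1+2^{-s/4}|x|\bigr).
\]

\begin{lemma}\label{lem:gain}
Let $\omega\in\mathcal D_{\kappa,\gamma}$, $0\ne\ell\in\mathcal L$ and $|\omega\cdot\ell|<\vartheta_s$. Order the modes of $\ell$ so that $|n_1|\ge|n_2|\ge\cdots$. Then
\[
d_s|\ell|+\sum_{l\ge1}G_s(n_l)-2G_s(n_1)\ge6X,\quad X:=\log(1/\vartheta_s).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:submult} we may assume that $|\ell|\le6X/d_s\le X^2$. Call a mode \textit{high} if its modulus exceeds $X^{1/2}$. Let $Y$ be the sum of $\log|n_l|$ over the high modes with $l\ge3$. Since $|n_1|\le\sum_{l\ge2}|n_l|$ and $|n_l|\le|n_2|$,
\[
G_s(n_1)\le G_s(n_2)+\sum_{l\ge3}\min\{G_s(n_l),540\kappa\log2\}.
\]
As $2^{s/4}\le X^{1/4}$, we obtain $\sum_lG_s(n_l)-2G_s(n_1)\ge180\kappa Y$.

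We now use Bourgain's observation. We have $|\sum_jj^2\ell_j|\le2|\ell|$. If $n_1,n_2$ occur with the same sign in $\ell$, this bounds $n_1^2$ by $3|\ell|\la{n_3}^2$. Otherwise $n_1\ne n_2$, and it bounds $|n_1+n_2|\le|n_1^2-n_2^2|$, while the momentum bounds $|n_1-n_2|$. In both cases $|n_1|\le3|\ell|\la{n_3}^2$, so $\log\la{n_1}\le C\log X+2Y$.

The modes that are not high contribute at most $C\kappa X^{1/2}\log X$ to $\log D_\kappa(\ell)$. Each high mode contributes at most $3\kappa\log|n_l|$. By \eqref{eq:DC},
\[
X+\log\gamma\le\log D_\kappa(\ell)\le C\kappa X^{1/2}\log X+15\kappa Y.
\]
Hence $Y\ge X/(30\kappa)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use the admissible frames $(a^2,r^{(s)},\tau_s(r^{(s)})^2)$ and parameters $g_s$, where
\[
r^{(s)}_j=\bar a_j\exp\sum_{s'\ge s}G_{s'}(j),\quad\tau_0=\tfrac12,\quad\tau_{s+1}=\vartheta_s^3\tau_s,\quad g_0=3,\quad g_{s+1}=g_s-2d_s.
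\]
The sum $G=\sum_sG_s$ satisfies $xG'(x)=(2160\kappa/\log2)\log x+O(\kappa)$, and $2160/\log2<3200$. Thus \eqref{eq:quasi} applies to $\varphi-G-2\log\la\cdot$, and $r^{(0)}*r^{(0)}\le C\eps r^{(0)}$. By Lemma~\ref{lem:frames}(a), $\|H_6\|\le C\eps^4$ in the first frame. Write
\[
H=\omega\cdot I+\beta^{(0)}\cdot J+Q_0,
\]
where $Q_0$ contains no monomial $J_j$. Then $\|Q_0\|\le\vartheta_0^2$, and $\beta_j^{(0)}$ differs from $j^2+v_j-\omega_j$ by a fixed number of size $O(\eps^4)$. We take $\beta^{(0)}\in[-\vartheta_0^2,\vartheta_0^2]^\Z$ as the parameter.

Suppose that $\beta^{(s)}$ and $Q_s$ are defined, with $\|Q_s\|\le\vartheta_s^2$. Let $\hat\beta^{(s)}$ be the coordinatewise truncation of $\beta^{(s)}$ to $[-\vartheta_s^2,\vartheta_s^2]$. Apply Lemma~\ref{lem:average} to $\hat\beta^{(s)}\cdot J+Q_s$ with
\[
E=22\vartheta_s^2,\quad\vartheta=\vartheta_s,\quad d=d_s,\quad m=12,\quad\mu=\vartheta_s^{1/2}.
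\]
Write the result as $(\hat\beta^{(s)}+b^{(s)})\cdot J+Q_{s+1}$, where $Q_{s+1}$ contains no monomial $J_j$, and set $\beta^{(s+1)}=\beta^{(s)}+b^{(s)}$. Then $\|b^{(s)}\|_\infty\le\vartheta_s^2/2$.

Pass to the next frame by Lemma~\ref{lem:frames}(b), with $\mathcal C=\emptyset$, $\chi=e^{G_s}$ and $t=\vartheta_s^3$. The zero harmonic of $Q_{s+1}$ gains the factor $t$. The other harmonics lose at most $t^{-1}$ and gain $\vartheta_s^6$, either from $\mu^{12}$ or from Lemma~\ref{lem:gain}. Hence $\|Q_{s+1}\|\le C\vartheta_s^5\le\vartheta_{s+1}^2$.

The map $\beta^{(0)}\mapsto-\sum_sb^{(s)}$ is continuous in the product topology and preserves the parameter cube. It has a fixed point by the Schauder--Tychonoff theorem. There $\beta^{(s)}=-\sum_{s'\ge s}b^{(s')}$, so no truncation is active. This fixes $v$.

The $s$th transformation $\Phi_s$ is $O(\vartheta_s)$-close to the identity, with its derivative, on a complex neighbourhood of $\{I=a^2\}$ of fixed width in the metric of the $s$th frame. These metrics increase with $s$. The maps $\Psi_s=\Phi_0\circ\dots\circ\Phi_{s-1}$ are therefore uniformly Lipschitz, and $\Psi_s(ae^{i\theta})$ converges on a complex strip. The limit has the form \eqref{eq:torus}, with $f$ holomorphic and $O(\eps)$. By Cauchy's estimate it is injective. The solution of $\omega\cdot I+\beta^{(s)}\cdot J+Q_s$ starting at $ae^{i\theta}$ stays $O(\vartheta_s)$-close to $ae^{i(\theta+\omega t)}$ for $|t|\le1/\vartheta_s$. Its image under $\Psi_s$ solves \eqref{eq:nls}. Letting $s\to\infty$ proves the invariance.
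\end{proof}

\section{A fixed frequency with nested resonances}\label{sec:freq}

The rest of the paper proves Theorem~\ref{thm:B}, and the notation of Section~\ref{sec:A} is released.

\subsection{The tree construction}

A \textit{scale} is a triple $(n,S,\delta)$, with $n$ and $S$ positive integers, such that
\begin{equation}\label{eq:scale}
\delta\ge1/n,\quad S\le10^{-20}\log(1/\delta).
\end{equation}
Fix $\alpha=1/20$ and $\eta=10^{-4}$. To a scale we attach
\begin{equation}\label{eq:parameters}
K=2^S\le\delta^{-10^{-20}},\quad\varrho=\delta^{10^{-8}},\quad\eps=\delta^{10^{-6}},\quad\delta_s=\delta^{2^s}\ \ (s\ge0),\quad\delta_{-1}=\delta.
\end{equation}
Thus $\eps=\varrho^{100}$ and $\eps^{2^s}=\delta_s^{\eta/100}$. The scale is \textit{matched} to $\varphi$ if
\begin{equation}\label{eq:matched}
\bigl|6\varphi(n)-(S+1+2\alpha)\log(1/\delta)\bigr|\le\log(1/\eps).
\end{equation}

The \textit{cluster} is $\mathcal C=\Z\cap[n-36K,n+36K]$. With $n'=n-36K$, consider the $K$ vectors
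\begin{equation}\label{eq:leaves}
e_{n'}+e_{n'+4l}+e_{n'+5l}-e_{n'+l}-e_{n'+2l}-e_{n'+6l},\quad5K<l\le6K.
\end{equation}
They lie in $\mathcal L$ and satisfy $\sum_jj^2\ell_j=0$. Any two of them share only the mode $n'$. Place them at the leaves of a complete binary tree of depth $S$. Place their reflections under $j\mapsto2n-j$ at the leaves of a second tree. The two trees share only the mode $n$.

Let $\mathcal B_s$ be the set of nodes of level $s$ in both trees, the leaves having level $0$. For a node $B$, let $\lambda_B$ be the sum of the leaf vectors below it. Let $\Lambda_s$ be the group generated by the $\lambda_B$ with $B\in\mathcal B_s$, and write $\lambda_1,\lambda_2$ for the two root vectors. For $B\in\mathcal B_s$ and siblings $B',B''\in\mathcal B_s$,
\begin{equation}\label{eq:products}
|\lambda_B|=6\cdot2^s,\quad\lambda_{B'}\cdot\lambda_{B''}=4^s,\quad\lambda_\nu\cdot\lambda_\nu=K^2+5K,\quad\lambda_1\cdot\lambda_2=1.
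\end{equation}
Each leaf has at least four modes that belong to no other leaf. The vectors of a given level are therefore independent, and
\begin{equation}\label{eq:long}
|\ell|\ge8\cdot2^s\quad\text{for }\ell\in\Lambda_s\setminus\{0,\pm\lambda_B:B\in\mathcal B_s\}.
\end{equation}
We prescribe the divisor of $B\in\mathcal B_s$ on the scale $\delta_B=\delta_s$, except that $\delta_B=\eps^{-6}\delta$ for the leaves of the second tree. This exception will make the second root interaction weaker than the first.

\subsection{The lengths needed for the reduction}

We measure modes by a size for which the cluster is small:
\[
|j|_*=1+\min_{l\in\Z}\bigl(|l|+|j-ln|\bigr).
\]
This sequence is subadditive and submultiplicative. It satisfies $|j|_*\le2\la j$, and $2\le|j|_*\le38K$ on $\mathcal C$. Comparison with $\Z^2$ gives $\sum_j|j|_*^{-3}\le C$ with an absolute constant.

Let $\mathcal G=\{0\ne\ell\in\mathcal L:|\sum_jj^2\ell_j|\le2|\ell|\}$. If $\omega_j-j^2\in[0,1]$, this set contains every nonzero harmonic with $|\omega\cdot\ell|<1$. List the sizes $|\cdot|_*$ of the modes of $\ell$ as $m_1\ge m_2\ge\cdots$, and define the cost
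\[
\mathsf c(\ell)=p\sum_{l\ge3}\log(C_0m_l),\quad p=3\cdot10^{10}.
\]
The absolute constant $C_0$ is fixed in Lemma~\ref{lem:cost}. The averaging thresholds are
\[
\vartheta_{-1}=\varrho,\quad\vartheta_s=\delta_s^{1+\eta}\quad(0\le s<S).
\]

A vector $\omega$ with $\omega_j-j^2\in[0,1]$ is \textit{adapted} to the scale if
\begin{equation}\label{eq:divisors}
\tfrac12\delta_B\le|\omega\cdot\lambda_B|\le3\delta_B\quad\text{for every node }B,
\end{equation}
and if there are lengths $\psi_{-1}\ge\psi_0\ge\dots\ge\psi_S=0$ such that
\begin{gather}
\psi_{-1}\le4K\log(1/\delta)\ \text{ on }\mathcal L,\qquad\psi_{-1}\le\mathsf c\ \text{ on }\mathcal G,\label{eq:psi1}\\
e^{\psi_{s+1}(\ell)-\psi_s(\ell)}\le\delta_s^4\quad\text{if }\ell\notin\Lambda_{s+1},\ |\omega\cdot\ell|<\vartheta_s,\ -1\le s<S.\label{eq:psi2}
\end{gather}
By \eqref{eq:psi2}, every small divisor that we have not prescribed comes with a gain in the norm.

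\begin{proposition}\label{prop:frequency}
There is an absolute constant $\gamma_0>0$ with the following property. Let a sequence of scales be chosen successively, each $\delta$ being sufficiently small in terms of the preceding scales. Then some $\omega\in\mathcal D_{1,\gamma_0}$ is adapted to all of them.
\end{proposition}

The proof is given in Section~\ref{sec:aux}. The next two sections establish the dynamical statement.

\begin{proposition}\label{prop:notorus}
Assume \eqref{eq:range} and let $\Gamma>0$. There is $S_0(\varphi,\Gamma)$ such that the following holds for every scale matched to $\varphi$ with $S\ge S_0$, and every $\omega$ adapted to it. For no real sequence $v$ does \eqref{eq:nls} have a torus with frequency $\omega$, amplitudes $\eps e^{-\varphi(j)}$ and distortion at most $\Gamma$.
\end{proposition}

\section{Amplification along the trees}\label{sec:cascade}

Suppose that $v$ and $U$ contradict Proposition~\ref{prop:notorus}. Constants may depend on $\varphi$ and $\Gamma$. The symbol $o(1)$ refers to $S\to\infty$, which forces $\delta\to0$. All estimates are uniform in $v$, in the level $s$ and in the point $\theta\in\T^\Z$.

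\subsection{The frames}

Put $r_j^\circ=\varrho|j|_*^{-3}$ and $r_j^\bullet=\varrho^2|j|_*^{-p-3}$.

\begin{lemma}\label{lem:admissible}
The sequence $r^\bullet/\bar a$ is submultiplicative and is at least $\varrho^2/(C\eps)$.
\end{lemma}
\begin{proof}
Write
\[
\log\frac{r_j^\bullet}{\bar a_j}=\log\frac{\varrho^2}{e^{\Gamma+2}\eps}+\bigl(\varphi(j)-2(p+3)\log\la j\bigr)+(p+3)\log\frac{\la j^2}{|j|_*}.
\]
The second term satisfies \eqref{eq:quasi}, by \eqref{eq:range}. So does the third: if $m=\min\{\la j,\la{j'}\}$, then
\[
\la{j+j'}\le2\la j\la{j'}/m,\quad|j|_*|j'|_*\le4m^2|j+j'|_*.
\]
The first term tends to infinity and absorbs the constants.
\end{proof}

For $0\le s<S$, set
\[
\rho_s=\delta^{(s+2+2\alpha)/6},\quad\tau_s=\delta_s^{1+\alpha},\quad g_s=2-s/S.
\]
By \eqref{eq:matched}, $\bar a_n\le\rho_s\le r_n^\bullet$. Define $r^{(s)}=\bar a^{1-y}(r^\bullet)^y$, where $y\in[0,1]$ is determined by $r_n^{(s)}=\rho_s$. The ratios $r^\bullet/r^{(0)}$, $r^{(s)}/r^{(s+1)}$ and $r^{(s)}/\bar a$ are submultiplicative. On $\mathcal C$ we have $\frac12\le a_j/a_n\le2$ and $|j|_*^{p+3}\le1/\varrho$. Hence
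\begin{equation}\label{eq:cluster}
r_j^\bullet\ge\varrho^3,\quad\tfrac12\varrho\rho_s\le r_j^{(s)}\le2\rho_s,\quad j\in\mathcal C.
\end{equation}
The action widths are
\[
w_j^{(s)}=\tau_s\quad(j\in\mathcal C),\qquad w_j^{(s)}=\tau_s(r_j^{(s)})^2\quad(j\notin\mathcal C).
\]
Since $\tau_s\le\delta^{1/3}\rho_s^2$, we have $w^{(s)}\le(r^{(s)})^2/2$.

\subsection{The inductive statement}

We construct successive averaging transformations, which together change each $\log q_j$ by $o(1)$. Let $z^{(s)}$ be the point $U(\theta)$ in the coordinates of level $s$, and let $I^{(s)}$ be its actions. Norms of level $s$ refer to the admissible frame $(I^{(s)},r^{(s)},w^{(s)})$, the length $\psi_s$ and the parameter $g_s$. Put $\mathcal M=\sum_jI_j^{(0)}\asymp\eps^2$. For $B\in\mathcal B_s$, let $e_B=\eps^{6\cdot2^s}$ if $s\ge1$ and $B$ is in the second tree, and let $e_B=1$ otherwise.

\begin{proposition}\label{prop:cascade}
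For $0\le s<S$, the Hamiltonian of level $s$ is
\[
\omega\cdot I+\beta^{(s)}\cdot J+N_s(I)+W_s+R_s,\quad W_s=\sum_{B\in\mathcal B_s}c_B\bigl(q^{\lambda_B}+q^{-\lambda_B}\bigr),
\]
where $N_s=O(J^2)$, the $c_B$ are real numbers, and
\begin{gather}
\|N_s\|\le\delta_s^{1+\alpha-2\eta/3},\quad\|R_s\|\le\delta_s^{1+4\alpha},\label{eq:H1}\\
\bigl|D^2N_s(I^{(s)})[\lambda,\lambda']+6\mathcal M\,\lambda\cdot\lambda'\bigr|\le(s+1)\eps^5|\lambda||\lambda'|,\quad\lambda,\lambda'\in\Lambda_0,\label{eq:H2}\\
\eps^{3(2^s-1)}\le|c_B|\,\delta_s^s/e_B\le13^{2^s},\quad B\in\mathcal B_s.\label{eq:H3}
\end{gather}
\end{proposition}

We first draw two consequences of these bounds at a given level. By \eqref{eq:cluster} and \eqref{eq:H3},
\begin{equation}\label{eq:size}
\delta_s^{2+2\alpha+\eta}\le|c_B|(r^{(s)})^{[\lambda_B]}\le C^{2^s}\delta_s^{2+2\alpha}.
\end{equation}
Each leaf vector has cost at most $4p\log(38C_0K)\le\log(1/\varrho)$. Subadditivity gives $e^{\psi_s(\lambda_B)}\le\varrho^{-2^s}$. It follows that $\|W_s\|\le\eps^{-2^s}\delta_s^{1+\alpha}$, and so
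\[
\|N_s+W_s+R_s\|\le E':=3\delta_s^{1+\alpha-2\eta/3}.
\]

The torus now controls $\beta^{(s)}$. By \eqref{eq:field}, the solution starting at $z^{(s)}$ stays in the domain for $|t|\le1/(CE')$, and its angles differ by at most $1$ from a rotation with frequency $\omega+\beta^{(s)}$. By uniqueness, its image in the original coordinates is $U(\theta+\omega t)$. Comparison with \eqref{eq:torus} gives $|\beta_j^{(s)}|\le CE'$ for every $j$. Therefore
\begin{equation}\label{eq:E}
\|\beta^{(s)}\cdot J\|+\|N_s\|+\|W_s\|+\|R_s\|\le E_s:=\delta_s^{1+\alpha-\eta}.
\end{equation}

\subsection{The first level}

In the admissible frame $(0,r^\circ,(r^\circ)^2)$, with $\psi=0$ and $g=3$, we have $\|H_6\|\le C\varrho^4$. Comparing angular velocities on the torus as above shows that $\beta_j=j^2+v_j-\omega_j$ is $O(\varrho^4)$. Apply Lemma~\ref{lem:average} to $P=\beta\cdot I+H_6$ with
\[
\vartheta=\mu=\varrho,\quad d=1,\quad m=\lfloor1/\varrho\rfloor.
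\]
This defines $z^{(0)}$, and $\|\Pi P^+\|\le\varrho^m\le\delta^{4K+4}$.

Pass to $(0,r^\bullet,(r^\bullet)^2)$ by Lemma~\ref{lem:frames}(b), with $t=1$ and the empty set in place of $\mathcal C$. For $\ell\ne0$ we have $m_1\le|\ell|m_2\le2^{|\ell|-2}m_2$. The harmonic $\ell$ therefore gains the factor
\[
\varrho^{|\ell|-2}(m_1/m_2)^p\prod_{l\ge3}m_l^{-p}\le e^{-\mathsf c(\ell)}.
\]
In this frame and with the length $\psi_0$, conditions \eqref{eq:psi1} and \eqref{eq:psi2} give $\|P^+\|\le1$. They also show that the harmonics outside $\Lambda_0$ have norm at most $2\delta^4$.

All generating functions have degree at least six in $(q,\bar q)$, and bracketing with $\beta\cdot I$ preserves harmonics. Hence $(1-\Pi)(P^+-P)$ has degree at least ten. The coefficient of a leaf monomial in $H_6$ is $12$. The zero harmonic of $H_6$ is, as computed for instance in \cite{TL26},
\[
2\Bigl(\sum_jI_j\Bigr)^3-3\Bigl(\sum_jI_j\Bigr)\sum_jI_j^2+\frac43\sum_jI_j^3.
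\]
Its Hessian at $I^{(0)}$ on $\Lambda_0$ equals $-6\mathcal M\lambda\cdot\lambda'+8\sum_jI_j^{(0)}\lambda_j\lambda_j'$, and $I_j^{(0)}\le\delta$ on $\mathcal C$. By Lemma~\ref{lem:admissible}, $I^{(0)}\le C(\eps/\varrho^2)^2(r^\bullet)^2$. In view of \eqref{eq:cluster}, the terms of degree at least ten change a leaf coefficient at $I^{(0)}$ by $O(\eps^4\varrho^{-26})$. They change the Hessian entries on $\mathcal C$ by $O(\eps^6\varrho^{-18})$. Taking $c_B$ to be the leaf coefficient at $I^{(0)}$, we obtain \eqref{eq:H2} and \eqref{eq:H3} for $s=0$.

Next re-expand at $I^{(0)}$, with widths $\eps$ on $\mathcal C$ and $\eps(r_j^\bullet)^2$ elsewhere. This costs a factor $1/\eps$. Apply Lemma~\ref{lem:frames}(b) with $t=\tau_0/\eps$ and $\chi=r^\bullet/r^{(0)}$, which is at least $\eps/\rho_0$ on $\mathcal C$. We find $\|N_0\|\le\eps^{-2}\tau_0$. The remainder consists of the harmonics outside $\Lambda_0$, the leaf harmonics with $|k|\ge1$, and the harmonics in \eqref{eq:long}. Thus
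\[
\|R_0\|\le2\delta^4/\tau_0+\eps^{-7}\rho_0^6+\eps^{-8}\rho_0^8/\tau_0\le\delta^{1+4\alpha}.
\]
This proves \eqref{eq:H1} for $s=0$.

\subsection{From one level to the next}\label{sec:step}

Assume the statement at level $s<S$. Apply Lemma~\ref{lem:average} with
\[
N=\beta^{(s)}\cdot J+N_s,\quad W=W_s,\quad E=E_s,\quad\vartheta=\vartheta_s,\quad d=1/S,\quad m=100,\quad\mu=\delta_s^{\alpha-3\eta}.
\]
Its hypotheses follow from \eqref{eq:divisors}, \eqref{eq:H1} and \eqref{eq:E}. The transformation moves actions by at most $\mu w^{(s)}$ and logarithms by $O(\mu)$. It defines $z^{(s+1)}$. The next action box lies in $\{|I-I^{(s)}|\le w^{(s)}/2\}$, so the transformations can be composed.

With the length $\psi_{s+1}$, the harmonics of $P^+$ outside $\Lambda_{s+1}$ have norm at most $3\delta_s^4E_s$. This follows from $\mu^{100}\le\delta_s^4$ and \eqref{eq:psi2}. By \eqref{eq:cauchy} and Cauchy's estimate, the changes of the zero harmonic and of the centre alter the Hessian entries on $\mathcal C$ by at most $C\mu E_s/\tau_s\le\eps^5$. This gives \eqref{eq:H2} at level $s+1$.

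We compute the new coefficients from \eqref{eq:third}. The harmonics of the explicit brackets are sums of two or three vectors $\pm\lambda_{B'}$ of level $s$. Such a sum lies in $\Lambda_{s+1}$ only if it has two terms and equals $0$ or $\pm\lambda_B$, with $B\in\mathcal B_{s+1}$. Let $B',B''$ be the children of $B$. Their only common mode has the same sign in both, so $\{q^{\lambda_{B'}},q^{\lambda_{B''}}\}=0$. Hence only $\frac12\{\{N,F\},F\}$ contributes to $\lambda_B$. By \eqref{eq:monomials}, this harmonic of $P^+$ is
\begin{equation}\label{eq:recursion}
C_B(I)q^{\lambda_B}=\frac{c_{B'}c_{B''}\,D^2N_s(I)[\lambda_{B'},\lambda_{B''}]}{(\omega\cdot\lambda_{B'})(\omega\cdot\lambda_{B''})}\,q^{\lambda_B}+O(\mu^3E_s).
\end{equation}
It has norm $O(\mu^2E_s)$. The nonzero harmonics in $\Lambda_{s+1}$ other than the $\pm\lambda_B$ have total norm $O(\mu^3E_s)$.

Set $c_B=C_B(I^{(s+1)})$. By \eqref{eq:products} and the Hessian estimate, the Hessian in \eqref{eq:recursion} equals $-6\mathcal M4^s(1+o(1))$ at this point. Multiply the coefficients by $(r^{(s)})^{[\lambda_B]}$. By \eqref{eq:size}, the explicit term has modulus at least $\delta_s^{2+4\alpha+3\eta}$. By \eqref{eq:cauchy}, the error is at most $C\tau_s\mu^3E_s\le\delta_s^{2+5\alpha-11\eta}$. The explicit term dominates, and
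\[
\frac{|c_B|\delta_{s+1}^{s+1}}{e_B}\asymp\mathcal M4^s\cdot\frac{|c_{B'}|\delta_s^s}{e_{B'}}\cdot\frac{|c_{B''}|\delta_s^s}{e_{B''}}.
\]
The factor comparable to $\mathcal M4^s$ lies in $[\eps^3,1]$. This gives \eqref{eq:H3} at level $s+1$. So far the argument includes the case $s+1=S$.

If $s+1<S$, re-expand at $I^{(s+1)}$ with widths $w^{(s)}/2$. Then apply Lemma~\ref{lem:frames}(b) with $t=2\tau_s$ and $\chi=r^{(s)}/r^{(s+1)}$. On $\mathcal C$ we have $\chi_j\ge\eps\delta^{-1/6}$. A harmonic supported in $\mathcal C$ with $|\ell|\ge6b\,2^{s+1}$ therefore gains $\delta_{s+1}^{b(1-\eta)}$. Since $E_s/t\le\delta_{s+1}^{-\eta/2}$, the new norms are bounded as follows:
\[
\begin{array}{ll}
\text{zero harmonic, }|k|\ge2:&CtE_s\le C\delta_{s+1}^{1+\alpha-\eta/2},\\[3pt]
\text{harmonics outside }\Lambda_{s+1}:&C\delta_s^4E_s/t\le\delta_{s+1}^{2-\eta},\\[3pt]
\text{harmonics }\pm\lambda_B,\ |k|\ge1:&CE_s\delta_{s+1}^{1-\eta}\le\delta_{s+1}^{3/2},\\[3pt]
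\text{other nonzero harmonics in }\Lambda_{s+1}:&C\delta_{s+1}^{4(1-\eta)/3}E_s/t\le\delta_{s+1}^{13/10}.
\end{array}
\]
The last line uses \eqref{eq:long}. As $1+4\alpha=6/5$, these bounds give \eqref{eq:H1} and complete the proof of Proposition~\ref{prop:cascade}.

\section{Two coupled pendula and a runaway estimate}\label{sec:pendula}

\subsection{Equations for the root angles}

Put $\Delta=\delta_{S-1}$ and $w=w^{(S-1)}$. After the last averaging in Section~\ref{sec:step}, the Hamiltonian is
\[
\omega\cdot I+N(I)+\sum_{\nu=1,2}C_\nu(I)\bigl(q^{\lambda_\nu}+q^{-\lambda_\nu}\bigr)+R.
\]
In the frame of level $S-1$, with $\psi=0$ and $g=1$, the last three terms have norms at most
\begin{equation}\label{eq:final}
2\Delta^{1+\alpha-\eta},\quad\Delta^{1+3\alpha-8\eta},\quad\Delta^{1+4\alpha-11\eta},
\end{equation}
respectively. Let $z(t)$ be the solution starting at $z^{(S)}$, and put $c_\nu=C_\nu(I^{(S)})$. Define
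\[
\Theta_\nu=\lambda_\nu\cdot\arg z+\arg c_\nu,\quad h_\nu=2|c_\nu z(0)^{\lambda_\nu}|,\quad A_{\nu\nu'}=-D^2N(I^{(S)})[\lambda_\nu,\lambda_{\nu'}].
\]
By \eqref{eq:H2}, $A_{\nu\nu'}=6\mathcal M(\lambda_\nu\cdot\lambda_{\nu'}+o(1))$. By \eqref{eq:matched}, $a_n^6\delta^{-(S+1+2\alpha)}\in[\eps^7,\eps^5]$. Since $|z_j(0)|\asymp a_n$ on $\mathcal C$, estimate \eqref{eq:H3} yields
\begin{equation}\label{eq:strength}
\Omega:=\sqrt{A_{11}h_1}\ge\Delta^{1+2\alpha+\eta},\qquad\Delta^\eta\le\eps^{10K}\le\varpi:=\frac{h_2}{h_1}\le\eps^{2K}.
\end{equation}

We choose the point $\theta$ now. By Section~\ref{sec:flows}, $z^{(S)}$ and the nonzero real numbers $c_\nu$ depend continuously on $\theta$. Thus $\Theta_\nu(0)-\lambda_\nu\cdot\theta$ has a bounded continuous lift. In each tree, pick a mode belonging to a single leaf, with coefficient $+1$. As a function of these two angles, $(\Theta_1(0),\Theta_2(0))$ is a bounded continuous perturbation of the identity of $\R^2$. It is onto by Brouwer's theorem, so we may arrange that
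\begin{equation}\label{eq:start}
\Theta_1(0)=\pi,\quad\Theta_2(0)=-\pi/2.
\end{equation}

Let $|t|\le T:=\Delta^{-1-2\alpha-10\eta}$. The zero harmonic does not move the actions. By \eqref{eq:field} and \eqref{eq:final}, the solution stays in the domain, and both $I_j/w_j$ and $\log|z_j|$ vary by at most $\Delta^{\alpha-19\eta}$. Using \eqref{eq:cauchy} to freeze $C_\nu$ and the moduli, we get
\[
\Bigl|\dot I_j-\sum_\nu\lambda_{\nu,j}h_\nu\sin\Theta_\nu\Bigr|\le w_j\Delta^{1+4\alpha-28\eta}.
\]
With $p_\nu(t)=\int_0^th_\nu\sin\Theta_\nu$, it follows that
\[
\Bigl|I(t)-I(0)-\sum_\nu p_\nu\lambda_\nu\Bigr|\le w\Delta^{2\alpha-38\eta}.
\]
Expand $\nabla N$ to first order at $I(0)$, and bound the remainder by \eqref{eq:cauchy} and Cauchy's estimate. The nonzero harmonics contribute $O(K\Delta^{1+3\alpha-8\eta})$ to $\dot\Theta_\nu$. For suitable constants $\Omega_\nu$, we obtain
\begin{equation}\label{eq:angles}
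\Bigl|\dot\Theta_\nu-\Omega_\nu+\sum_{\nu'}A_{\nu\nu'}p_{\nu'}\Bigr|\le\Delta^{1+3\alpha-40\eta}.
\end{equation}
On the other hand, $z(t)$ represents $U(\theta+\omega t)$, and $|\omega\cdot\lambda_\nu|T\le3\Delta^2T\le1$. By \eqref{eq:torus},
\begin{equation}\label{eq:bounded}
|\Theta_\nu(t)-\Theta_\nu(0)|\le C_\Gamma K.
\end{equation}

\subsection{The runaway estimate}

Take $\Omega t$ as the new time, and set $V_\nu=(\Omega_\nu-\sum_{\nu'}A_{\nu\nu'}p_{\nu'})/\Omega$. By \eqref{eq:strength} and \eqref{eq:angles}, the following system holds for $|t|\le1/\varpi$:
\begin{equation}\label{eq:pendula}
|\dot\Theta_\nu-V_\nu|\le\varpi^5,\quad
\dot V_1=-\sin\Theta_1-b\varpi\sin\Theta_2,\quad
\dot V_2=-b\sin\Theta_1-b'\varpi\sin\Theta_2.
\end{equation}
Here $b=A_{12}/A_{11}$ and $b'=A_{22}/A_{11}$. By \eqref{eq:products} and \eqref{eq:strength},
\begin{equation}\label{eq:b}
\tfrac12K^{-2}\le b\le2K^{-2},\quad|b'|\le2,\quad0<\varpi\le K^{-20}.
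\end{equation}

\begin{lemma}\label{lem:runaway}
For large $K$, conditions \eqref{eq:start} and \eqref{eq:bounded}--\eqref{eq:b} cannot hold throughout $|t|\le1/\varpi$.
\end{lemma}
\begin{proof}
We first show that $\Theta_2$ hardly moves. Put $\phi=\Theta_2-b\Theta_1$ and $V=V_2-bV_1$. Then $|\dot V|\le3\varpi$, so
\[
|\phi(t)-\phi(0)-V(0)t|\le2\varpi t^2+\varpi^4.
\]
Taking $t=\varpi^{-1/2}$ and using \eqref{eq:bounded} gives $|V(0)|\le CK\varpi^{1/2}$. Hence $\phi(t)-\phi(0)=o(1)$ for $|t|\le\varpi^{-1/3}$. Also $b(\Theta_1(t)-\Theta_1(0))=O(1/K)$. Thus $\Theta_2=-\pi/2+o(1)$ on this interval.

Reversing time if necessary, assume that $V_1(0)\ge0$. Let $x(t)=\int_0^tV_1$, so that $|\Theta_1-\pi-x|\le\varpi^4$. On $[0,\varpi^{-1/3}]$,
\[
\ddot x\ge\sin x+\tfrac12b\varpi,\quad x(0)=0,\quad\dot x(0)\ge0.
\]
The velocity is positive for small $t>0$. As long as it remains so, multiplication by $\dot x$ and integration give
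\[
\dot x^2\ge4\sin^2(x/2)+b\varpi x.
\]
It therefore never vanishes, and $\dot x\ge|2\sin(x/2)|^{2/3}(b\varpi x)^{1/6}$. The reciprocal of this bound is locally integrable. So $x$ reaches $K^{3/2}$ within a time
\[
CK^{3/2}(b\varpi)^{-1/6}\le CK^2\varpi^{-1/6}\le\varpi^{-1/3}.
\]
This contradicts \eqref{eq:bounded}.
\end{proof}

Proposition~\ref{prop:notorus} follows.

\section{Completion of the proof}\label{sec:completion}

It remains to choose matched scales. Under \eqref{eq:range}, $\varphi(n)\le10^{-21}\log^2n$ for large $n$. Given a small $\delta$, put $S=\lfloor10^{-20}\log(1/\delta)\rfloor$. Since $\varphi(n)\to\infty$ and $\varphi(n+1)-\varphi(n)\to0$, some large $n$ satisfies \eqref{eq:matched}. For this $n$,
\[
6\cdot10^{-21}\log^2n\ge6\varphi(n)\ge10^{-20}\log^2(1/\delta),
\]
so $n\ge1/\delta$. Thus every small $\delta$, and hence every small $\eps$, belongs to a matched scale, with $S\to\infty$ as $\delta\to0$. Choose a rapidly decreasing sequence of values of $\delta$. Propositions~\ref{prop:frequency} and~\ref{prop:notorus} then give the first assertion of Theorem~\ref{thm:B}. The first value of $\delta$ can be any sufficiently small number, which gives Remark~\ref{rem:all}.

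For the assertion on polynomial decay, consider the intervals
\[
\mathcal J_k=\{c:|c/c_k-1|\le10^{-7}/k\}.
\]
Since $\sum_k1/k=\infty$, we can choose $c_k\in[10^{11},k/6]$, for large $k$, so that every $c\ge10^{11}$ belongs to infinitely many $\mathcal J_k$. For the $k$th scale, take $S=k$, take $\delta$ sufficiently small, and put
\[
n=\bigl\lceil\delta^{-(k+1+2\alpha)/(6c_k)}\bigr\rceil\ge1/\delta.
\]
This scale is matched to $c\log\la\cdot$ for every $c\in\mathcal J_k$. A frequency adapted to all these scales therefore serves for every $c\ge10^{11}$. This proves Theorem~\ref{thm:B}, subject to Proposition~\ref{prop:frequency}.

\section{Auxiliary estimates and selection of the frequency}\label{sec:aux}

\subsection{Summability of the cost}

Put $\zeta=3/p=10^{-10}$.

\begin{lemma}\label{lem:cost}
If the absolute constant $C_0$ is large enough, then $\sum_{\ell\in\mathcal G}e^{2|\ell|-\zeta\mathsf c(\ell)}\le1/2$.
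\end{lemma}
\begin{proof}
Fix $L=|\ell|$, the signs of all modes, and all modes except the two of largest size, $j$ and $j'$. If their signs are opposite, the momentum fixes $j-j'\ne0$, and $j^2-j'^2$ then determines the pair. If their signs agree, it fixes $j+j'$, and $j^2+j'^2$ determines the pair up to order. The definition of $\mathcal G$ allows $4L+1$ values of the quadratic expression. The sum is therefore at most
\[
\sum_{L\ge4}CLe^{2L}\Bigl(2\sum_j(C_0|j|_*)^{-3}\Bigr)^{L-2},
\]
which tends to zero as $C_0\to\infty$, uniformly in $n$.
\end{proof}

\subsection{The product Diophantine condition}

We take the clusters of the different scales to be disjoint, with $\sum1/n\le1$. In each leaf, call the mode $n'+4l$, or its reflection, the \textit{pivot}. Distinguish one child of every node that is not a leaf. The vectors $e_j$ with $j$ not a pivot, together with the $\lambda_B$ with $B$ a root or a distinguished child, form a $\Z$-basis of $\Z_*^\Z$.

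We define $\xi_j=\omega_j-j^2$ by independent values on this basis. If $j$ is not a pivot, $\xi_j$ is uniform on $[0.45,0.55]$. For a basis vector $\lambda_B$, the variable $\xi\cdot\lambda_B=\omega\cdot\lambda_B$ is uniform on $[\delta_B,2\delta_B]$. Descending from the roots gives \eqref{eq:divisors}, and the pivot coordinates lie in $[0,1]$.

Suppose that $\xi\cdot\ell$ involves a variable whose range has length $y$. Its coefficient is a nonzero integer, so \eqref{eq:DC} with $\kappa=1$ fails for $\ell$ with probability at most $C\gamma/(yD_1(\ell))$. Since $\sum_\ell D_1(\ell)^{-1}<\infty$, the vectors $\ell$ involving one of the variables $\xi_j$ contribute at most $C\gamma$.

For any other $\ell\ne0$, the restriction to some cluster lies in $\Lambda_s\setminus\Lambda_{s+1}$ for some $0\le s\le S$, where $\Lambda_{S+1}=\{0\}$. We may then take $y\ge\delta_s\ge n^{-2^s}$. Each node of level $s$ has $4\cdot2^s$ modes of its own, all at least $n/2$. Hence
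\[
\sum_{0\ne\ell\in\Lambda_s}D_1(\ell)^{-1}\le\bigl(1+4(n/2)^{-8\cdot2^s}\bigr)^{2K}-1\le n^{-2\cdot2^s}.
\]
As $D_1$ factorizes over disjoint supports, each scale contributes at most $C\gamma\sum_sn^{-2^s}\le C'\gamma/n$. For an absolute $\gamma_0>0$, we therefore have $\omega\in\mathcal D_{1,\gamma_0}$ with probability at least $1/2$.

\subsection{Construction of the lengths}

Fix one scale. Put
\[
\Xi=\log(1/\delta),\quad X_s=4\log(1/\delta_s),\quad L_s=\sum_{s\le s'<S}X_{s'}.
\]
Then $L_{-1}=4K\Xi$ and $L_S=0$. By Lemma~\ref{lem:cost}, the set $\mathcal G'=\{\ell\in\mathcal G:\mathsf c(\ell)\le L_{-1}\}$ is finite. Let $\mathcal L'$ be the group it generates.

We require the later clusters to avoid the modes of $\mathcal G'$, which holds if their values of $\delta$ are small. We also take the present $\delta$ so small that the variables of earlier scales have ranges of length at least $\varrho^{1/2}$. For $\ell\in\mathcal L'$ and small $\delta$, the coefficients of $\xi\cdot\ell$ in the independent variables have absolute sum at most $\Xi|\ell|$.

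\subsubsection{Revealing the frequency step by step}

Let $\mathcal F_{-1}$ be the trivial $\sigma$-algebra. For $-1\le s<S$, bisect the range of each variable until the pieces have length at most $\vartheta_s$, and let $\mathcal F_{s+1}$ record the pieces containing the variables. These $\sigma$-algebras increase. Let $\mathcal R_s$ be the set of $\ell\in\mathcal L'\setminus\Lambda_{s+1}$ such that $|\omega'\cdot\ell|<\vartheta_s$ for some $\omega'$ in the same cell of $\mathcal F_{s+1}$ as $\omega$. This set is symmetric and $\mathcal F_{s+1}$-measurable. Its elements satisfy $|\omega\cdot\ell|\le2\Xi|\ell|\vartheta_s$.

If $\ell\in\mathcal L'\setminus\Lambda_{s+1}$, then $\xi\cdot\ell$ involves a variable other than those of level greater than $s$ in the present trees. Given $\mathcal F_s$, this variable is uniform on an interval of length at least $\delta_s$ if $s\ge0$, and at least $\varrho^{1/2}$ if $s=-1$. Both $\delta_s^\eta$ in the first case and $\varrho^{1/2}$ in the second are at most $e^{-2\zeta X_s}$. Thus
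\begin{equation}\label{eq:conditional}
\mathbb P(\ell\in\mathcal R_s\mid\mathcal F_s)\le C\Xi|\ell|e^{-2\zeta X_s}.
\end{equation}

\subsubsection{Shortening the resonant harmonics}

On $\mathcal L'$, define
\begin{align*}
\phi_{-1}(\ell)&=\inf\Bigl\{\sum_l\mathsf c(\ell^l):\ \ell=\sum_l\ell^l,\ \ell^l\in\mathcal G'\Bigr\},\\
\phi_{s+1}(\ell)&=\inf\Bigl\{\phi_s(\ell^0)+\sum_{l\ge1}\bigl(\phi_s(\ell^l)-X_s\bigr):\ \ell=\sum_{l\ge0}\ell^l,\ \ell^0\in\mathcal L',\ \ell^l\in\mathcal R_s\ (l\ge1)\Bigr\},
\end{align*}
where the sums are finite and may be empty. The function $\phi_s$ is $\mathcal F_s$-measurable. If $\phi_s$ is nonnegative, even and subadditive, and if $\phi_s\ge X_s$ on $\mathcal R_s$, then $\phi_{s+1}$ has the first three properties as well. Moreover, $\phi_{s+1}\le\phi_s$ everywhere and $\phi_{s+1}\le\phi_s-X_s$ on $\mathcal R_s$.

We show that the condition $\phi_s\ge X_s$ on $\mathcal R_s$ holds at every step with high probability. Put $b_s=2-(s+1)/(S+1)$ and
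\[
Z_s=\sum_{\ell\in\mathcal L'}e^{b_s|\ell|-\zeta\phi_s(\ell)},\quad
Y_s=\sum_{\ell\in\mathcal R_s}e^{b_{s+1}|\ell|-\zeta(\phi_s(\ell)-X_s)}.
\]
Summing over all decompositions and using Lemma~\ref{lem:cost} gives
\[
Z_{-1}\le2,\qquad Z_{s+1}\le Z_s/(1-Y_s)\quad\text{if }Y_s<1.
\]
Call step $s$ successful if $Y_s\le1/(4(S+1))$, and stop at the first failure. Success implies $\phi_s\ge X_s$ on $\mathcal R_s$. If all earlier steps are successful, an event in $\mathcal F_s$, then $Z_s\le3$. On that event, \eqref{eq:conditional} and $|\ell|e^{-|\ell|/(S+1)}\le S+1$ give
\[
\mathbb E(Y_s\mid\mathcal F_s)\le C\Xi(S+1)e^{-\zeta X_s}Z_s\le C\Xi^2\delta^{4\zeta}.
\]
By Markov's inequality, some step fails with probability at most $C\Xi^4\delta^{4\zeta}$.

When all steps succeed, set
\[
\psi_s=\min\{\phi_s,L_s\}\ \text{ on }\mathcal L',\qquad\psi_s=L_s\ \text{ on }\mathcal L\setminus\mathcal L'.
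\]
These are decreasing lengths, $\psi_S=0$, and \eqref{eq:psi1} holds. A harmonic considered in \eqref{eq:psi2} lies either in $\mathcal R_s$ or outside $\mathcal L'$. Since $L_{s+1}=L_s-X_s$, in both cases $\psi_{s+1}(\ell)\le\psi_s(\ell)-X_s$. Hence $\omega$ is adapted to the scale.

Finally, take the $k$th value of $\delta$ so small that the failure probability is at most $2^{-k-2}$. With probability at least $1/4$, the vector $\omega$ belongs to $\mathcal D_{1,\gamma_0}$ and is adapted to every scale. Proposition~\ref{prop:frequency} follows, and with it Theorem~\ref{thm:B}.

\end{document}
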